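\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,hyperref}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{lemma}{Lemma}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}
  \newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[]{Nitsche's Disk Theorem Fails in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A disk of constant mean curvature in the unit ball of $\R^3$ which meets the boundary at a constant angle is flat or a spherical cap. We show that this is false in every higher dimension, even for embedded hypersurfaces. For each $n\geq3$ we construct embedded, non-umbilical free boundary hypersurfaces of constant mean curvature in $B^{n+1}$ which are diffeomorphic to $B^n$. We also construct embedded, nonflat minimal $n$-balls in $B^{n+1}$ with constant contact angle. That angle is less than $\pi/2$, and tends to $\pi/2$ as $n\to\infty$.

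The same construction gives non-rotational examples of both kinds which are diffeomorphic to $S^{n-1}\times[0,1]$.
\end{abstract}

\section{Introduction}
Capillary surfaces of simple topology in the unit ball are very rigid. Nitsche \cite{N} proved that an immersed free boundary disk of constant mean curvature in $B^3$ is flat or a spherical cap. Ros and Souam \cite{RS} treated arbitrary constant contact angles in space forms, and Fraser and Schoen \cite{FS} treated two-dimensional disks of higher codimension. For hypersurfaces of higher dimension, uniqueness is known under further hypotheses: Wang and Xia \cite{WX} assume stability, while in the free boundary minimal case Wheeler and Wheeler \cite{WW} assume a graphical condition and Santos \cite{S} assumes local conformal flatness.

These results leave open whether Nitsche's theorem holds as stated in higher dimensions: \emph{must a capillary hypersurface in $B^{n+1}$ which is diffeomorphic to $B^n$ be totally umbilical?} The corresponding questions for closed hypersurfaces have been answered. Hsiang \cite{H1} found non-round immersed spheres of constant mean curvature in $\R^{n+1}$, $n\geq3$, and the spherical Bernstein problem was settled by Hsiang \cite{H2}, Tomter \cite{T}, and recently Qin, Wang and Zhou \cite{QWZ}. In the ball we know of no earlier counterexample, even an immersed one. We prove:

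\begin{theorem}\label{thm: ball}
For each $n\geq3$ there is an angle $\theta_n\in(0,\pi/2)$, with $\frac1{2n-2}<\cos^2\theta_n<\frac1n$, for which the following hold.
\begin{enumerate}
\item For each $\theta\in[\theta_n,\pi/2]$ there are $H_*\geq0$ and $\epsilon>0$ such that, for every $H\in(H_*,H_*+\epsilon)$, the ball $B^{n+1}$ contains an embedded capillary hypersurface with mean curvature $H$ and contact angle $\theta$ which is diffeomorphic to $B^n$ and is not totally umbilical.
\item For every $\theta<\theta_n$ sufficiently close to $\theta_n$, the ball $B^{n+1}$ contains an embedded minimal capillary hypersurface with contact angle $\theta$ which is diffeomorphic to $B^n$ and is not flat.
\end{enumerate}
\end{theorem}

The case $\theta=\pi/2$ of part (1) is the setting of Nitsche's theorem, and shows that it fails in every dimension above the one in which he proved it. Part (2) shows that the constant angle version fails even for minimal hypersurfaces. We do not obtain $H=0$ and $\theta=\pi/2$ simultaneously; that case is not decided here.

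Our starting point is the method of Freidin, Gulian and McGrath \cite{FGM}, which rests on the equivariant geometry of Hsiang and Lawson \cite{HL}. They follow the profile curve of an $O(p)\times O(q)$-invariant minimal hypersurface until its tangent is radial, rescale it to fit the ball, and use a continuity argument when two pieces of boundary data must agree. The resulting hypersurfaces are never balls. We use their procedure to produce a capillary \emph{tube} $S^{n-2}\times B^2$, and a continuity argument to make it touch a spherical or flat cap, with the same mean curvature and angle, along a single boundary orbit $S^{n-2}$. The tube is a collar of that orbit, so joining it to the cap along the orbit gives a ball again.

The joining is done by a gluing argument. The idea of matching a small neck to Green's functions of the Jacobi operator comes from the work of Mazzeo, Pacard and Pollack \cite{MPP} and Kapouleas \cite{K}, and half-catenoid necks on the boundary were used by Folha, Pacard and Zolotareva \cite{FPZ}. For general contact angles we use a piece of one of Bonnet's classical minimal surfaces with planar lines of curvature.

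The dimension enters through the Jacobi fields of the tube. When $n=2$ the tube is a pair of caps, each of which can be rotated freely. When $n\geq3$ a strict inequality between two principal curvatures removes these Jacobi fields, and the tube can absorb the force exerted by the neck.

Attaching a second cap gives another family.

\begin{theorem}\label{thm: annulus}
Both parts of Theorem \ref{thm: ball} hold with $S^{n-1}\times[0,1]$ in place of $B^n$, and with examples which are not hypersurfaces of revolution.
\end{theorem}

In $B^3$, embedded non-rotational annuli of these two kinds are due to Cerezo, Fern\'andez and Mira \cite{CFM} and to Fern\'andez, Hauswirth and Mira \cite{FHM}. By contrast, Parise and Zhu \cite{PZ} proved that the critical catenoid is the only embedded free boundary minimal annulus there.

We construct the tubes in Section \ref{tubes}, study their Jacobi fields in Section \ref{jacobi} and describe the neck in Section \ref{neck}. Both theorems are proved in Section \ref{main proof}.

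\section{Notation and Conventions}\label{notation}
Throughout, $n\geq3$, $B=B^{n+1}$ is the closed unit ball and $X$ is the position vector. For a hypersurface $M$ with unit normal $\nu$ we put
\[ A=-d\nu,\qquad H=\operatorname{tr}A,\qquad w=\ip X\nu,\qquad L=\Delta+|A|^2 . \]

\begin{definition}
A compact hypersurface $M\subset B$ with $M\cap\partial B=\partial M$ is \emph{capillary}, with contact angle $\theta\in(0,\pi)$, if $H$ is constant and $w=\cos\theta$ on $\partial M$. It has \emph{free boundary} if $\theta=\pi/2$.
\end{definition}

Suppose only that $M$ meets $\partial B$ transversally along $\partial M$, and let $\eta$ be the outward conormal. Then $X=w\nu+\sqrt{1-w^2}\,\eta$ on $\partial M$, and we define
\[ \B f=\big(1+wA(\eta,\eta)\big)f-\sqrt{1-w^2}\,\partial_\eta f . \]
Consider a variation whose velocity $V$ is tangent to $\partial B$ along $\partial M$. Let $f=\ip V\nu$, and let $V^\partial$ be the component of $V$ tangent to $\partial M$. Since $\nu'=-\nabla f-A(V^\top)$, we have
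\begin{equation}\label{variation}
H'=Lf+\ip V{\nabla H}\ \text{ on }M,\qquad w'=\B f+V^\partial w\ \text{ on }\partial M .
\end{equation}
If $H$ is constant, then for every fixed vector $v$,
\begin{equation}\label{identities}
\Delta X=H\nu,\qquad L\ip v\nu=0,\qquad Lw=-H .
\end{equation}
If $M$ is capillary, then $\eta$ is a principal direction, and so
\begin{equation}\label{B translation}
\B\ip v\nu=\ip v{\nu+A(\eta,\eta)X}.
\end{equation}

We use the Schauder and $L^p$ estimates for the Robin problem $(L,\B)$, see \cite{ADN}. This problem is self-adjoint, so it is Fredholm of index zero on the functions invariant under a compact group of symmetries. We also use that a bounded solution of a homogeneous Robin problem, defined off a compact submanifold of codimension two, extends to a smooth solution. This follows from the usual logarithmic cutoff argument.

We write points of $\R^{n+1}=\R^{n-1}\times\R^2$ as
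\[ X=(x\xi,\,y\cos\chi,\,y\sin\chi),\qquad \xi\in S^{n-2},\quad x=r\cos\varphi,\quad y=r\sin\varphi, \]
with $0\le\varphi\le\pi/2$. Let $e=(0,1,0)$ and $G=O(n-1)\times O(1)$, where $O(1)$ acts by $\chi\mapsto-\chi$.

\begin{definition}
Let $H\geq0$ and $0<\theta\le\pi/2$, with $(H,\theta)\neq(0,\pi/2)$. Put $k=H/n$ and $\ell=\sqrt{1+2k\cos\theta+k^2}$. The \emph{cap} with these parameters is
\[ \C=\{X\in B:\ 2\ell\ip Xe=2\cos\theta+k(1+|X|^2)\},\qquad \nu=\ell e-kX . \]
\end{definition}
The cap is an umbilical $n$-ball with mean curvature $H$, and $w=\cos\theta+\frac k2(1-|X|^2)$. Dividing its equation by $|X|$ shows that
\begin{equation}\label{cap cone}
\sin\varphi\cos\chi\geq\sin\varphi_\C\ \text{ on }\C,\qquad\text{where}\quad\tan\varphi_\C=\frac{\cos\theta+H/n}{\sin\theta},
\end{equation}
with equality exactly on $\partial\C$.

\section{$O(n-1)\times O(2)$-invariant Capillary Hypersurfaces}\label{tubes}
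An $O(n-1)\times O(2)$-invariant hypersurface is generated by a profile curve $\gamma=(x,y)$, which we parametrize by arc length $s$. Write $\dot\gamma=(\cos\psi,\sin\psi)$ and $\nu=(\sin\psi,-\cos\psi)$. The principal curvatures are
\[ \kappa=-\dot\psi,\qquad \kappa_y=\frac{\cos\psi}y,\qquad \kappa_x=-\frac{\sin\psi}x, \]
the last with multiplicity $n-2$. We have
\begin{equation}\label{polar}
w=r\sin(\psi-\varphi),\quad \dot r=\cos(\psi-\varphi),\quad \dot\varphi=\frac w{r^2},\quad \dot w=-\kappa r\dot r .
\end{equation}
On functions of $s$, $\Delta f=J^{-1}(J\dot f)^{\cdot}$ with $J=x^{n-2}y$.

For $h\geq0$ let $\gamma_h$ solve
\begin{equation}\label{ode}
\kappa+\kappa_y+(n-2)\kappa_x=h,\qquad \gamma(0)=(1,0),\quad\psi(0)=\pi/2 .
\end{equation}
Near $s=0$ this reads $\frac d{dy}(y\cos\psi)=y\big(h+(n-2)\frac{\sin\psi}x\big)$, whose integrated form is solved by contraction. Thus $\gamma_h$ exists, depends continuously on $h$, and generates a hypersurface which is smooth across $y=0$. At $s=0$ we have $\kappa=\kappa_y=(h+n-2)/2>0$.

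\begin{lemma}\label{profile}
Let $s_0\in(0,\infty]$ be the first zero of $\psi-\varphi$ on $\gamma_h$. For finite $s\in(0,s_0]$,
\begin{equation}\label{curvatures}
0<\varphi\le\psi<\frac\pi2,\qquad \kappa_x<0\le\frac hn<\kappa<\kappa_y .
\end{equation}
On this interval $\psi-\varphi$ has negative derivative, and it decreases from $\pi/2$ to $0$. If $h>0$ then $s_0<\infty$.
\end{lemma}
\begin{proof}
Before $s_0$ the angle $\varphi$ increases, by \eqref{polar}. Also $\psi<\pi/2$ for small $s>0$, and $\psi$ cannot return to $\pi/2$, because there \eqref{ode} gives $\dot\psi=-h-(n-2)/x<0$. Hence $x$ and $y$ increase, the solution exists up to $s_0$, and $\kappa_x<0<\kappa_y$. In particular $|A|^2>h^2/n$.

Integrating $Lw=-h$ and $\Delta(r^2/2)=n+hw$ gives
\[ J\kappa r\dot r=\int_0^sJ\,(h+|A|^2w)>\frac hn\int_0^sJ\,(n+hw)=\frac hn\,Jr\dot r , \]
so $\kappa>h/n$. Next,
\[ \dot\kappa_y=(\kappa-\kappa_y)\frac{\dot y}y,\qquad \dot\kappa_x=(\kappa-\kappa_x)\frac{\dot x}x>0 . \]
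Since $\kappa_y-\kappa=2\kappa_y+(n-2)\kappa_x-h$, it follows that
\begin{equation}\label{strict}
\big(y^2(\kappa_y-\kappa)\big)^{\cdot}=(n-2)\,y^2\dot\kappa_x>0 .
\end{equation}
This proves \eqref{curvatures}.

Finally, $\dot\psi-\dot\varphi=-\kappa-w/r^2<0$. If $h>0$, then $\dot\psi<-h/n$ forces $s_0<\infty$. If $s_0=\infty$ and $\psi-\varphi\geq c>0$, then $\dot\varphi\geq\sin c/(1+s)$, which is impossible because $\varphi$ is bounded.
\end{proof}

Let $0<\theta\le\pi/2$ and $(h,\theta)\neq(0,\pi/2)$. By Lemma \ref{profile} there is a unique $s_1\in(0,s_0]$ at which $\psi-\varphi=\pi/2-\theta$, and it depends continuously on $(h,\theta)$. Both $r$ and $\varphi$ are strictly increasing on $[0,s_1]$. Therefore $\gamma_h|_{[0,s_1]}/r(s_1)$ generates an embedded capillary hypersurface $\T\cong S^{n-2}\times B^2$ with contact angle $\theta$ and mean curvature $H=h\,r(s_1)\geq h$. We call it a \emph{tube}, and put $\varphi_\T=\varphi(s_1)$. Then
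\begin{equation}\label{tube cone}
\varphi\le\varphi_\T\ \text{ on }\T,\quad\text{with equality exactly on }\partial\T .
\end{equation}

\begin{lemma}\label{touch}
There is $\theta_n\in(0,\pi/2)$ with $\frac1{2n-2}<\cos^2\theta_n<\frac1n$ and the following property. For each $\theta\in[\theta_n,\pi/2]$ there are a tube and a cap, with contact angle $\theta$ and a common mean curvature $H_*\geq0$, such that $\varphi_\T=\varphi_\C$. For $\theta=\theta_n$ we can take $H_*=0$.
\end{lemma}
\begin{proof}
We compare each tube with the cap having the same $H$ and $\theta$.

First let $h=0$. By \eqref{cap cone}, $\varphi_\C=\pi/2-\theta$, so $\varphi_\C-\varphi_\T=(\psi-2\varphi)(s_1)$. On $[0,s_0)$ the function $\psi-2\varphi$ decreases strictly from $\pi/2$ to a negative limit, and $s_1$ increases with $\theta$. Hence there is $\theta_n$ such that $\varphi_\C-\varphi_\T$ vanishes for $\theta=\theta_n$ and is negative for $\theta_n<\theta<\pi/2$. Equation \eqref{ode} and $0<\kappa<\kappa_y$ give
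\[ 1<(n-2)\tan\psi\tan\varphi<2 . \]
Substituting $\psi=2\varphi$ and $\sin\varphi=\cos\theta_n$ yields the bounds on $\theta_n$.

Now fix $\theta\in(\theta_n,\pi/2]$ and vary $h$. As $h\to\infty$ we have $H\to\infty$, so $\varphi_\C\to\pi/2$. On $\partial\T$ we have $H<2\kappa_y\le2/\sin\varphi_\T$, so $\varphi_\T\to0$. Thus $\varphi_\C>\varphi_\T$ for large $h$.

For small $h$ the opposite inequality holds. If $\theta<\pi/2$, this follows by continuity from the case $h=0$. If $\theta=\pi/2$, then on $\gamma_h$
\[ 1=w(0)-w(s_1)=\int_0^{s_1}\kappa r\dot r\geq\frac h{2n}\big(r(s_1)^2-1\big). \]
So $H^2\le h^2+2nh$, and $\varphi_\C\to0$ as $h\to0$. On the other hand $\varphi_\T$ exceeds the corresponding angle for the parameters $(h,\pi/4)$, which has a positive limit. The intermediate value theorem completes the proof.
\end{proof}

For the pair given by Lemma \ref{touch}, write $\varphi_*=\varphi_\T=\varphi_\C$. By \eqref{cap cone} and \eqref{tube cone}, $\T$ and $\C$ lie on opposite sides of the cone $\{\varphi=\varphi_*\}$, and
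\begin{equation}\label{K}
\T\cap\C=K:=\{r=1,\ \varphi=\varphi_*,\ \chi=0\}\cong S^{n-2}.
\end{equation}

\section{Jacobi Fields on Tubes and Caps}\label{jacobi}
\begin{lemma}\label{nondegenerate}
Let $\Sigma$ be a tube or a cap.
\begin{enumerate}
\item The only $G$-invariant solution of $Lf=0$, $\B f=0$ is $f=0$.
\item If $c_1,c_2\geq0$ are constants, not both zero, then the $G$-invariant solution of $Lf=c_1$, $\B f=c_2$ is positive on $\partial\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be a tube, and use the rescaled profile curve. On functions $f(s)\cos m\chi$ the operator $L$ acts as $L_m=L_0-m^2/y^2$. Let $f_m$ be the solution of $L_mf_m=0$ which is regular at $s=0$ and positive for small $s>0$; it is unique up to a factor. For (1) we must show that $\B f_m\neq0$ for all $m\geq0$. We use the identity
\begin{equation}\label{wronskian}
J\,(p\dot f-f\dot p)=\int_0^sJ\,(pL_0f-fL_0p).
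\end{equation}

For $m=1$, \eqref{identities} gives $f_1=\cos\psi$, which is positive for $s>0$. By \eqref{B translation} and \eqref{curvatures},
\[ \B f_1=\cos\psi-\kappa y=y(\kappa_y-\kappa)>0 . \]

For $m=0$, take $p=w$ in \eqref{wronskian}. The right side is $H\int Jf_0$, so $f_0/w$ is nondecreasing while $f_0>0$. Hence $f_0>0$ wherever $w>0$. If $w$ vanishes at the endpoint, then $H>0$, and \eqref{wronskian} gives $-f_0\dot w>0$ there. So $f_0>0$ on the closed interval. Taking next $p=f_0$ and $f=f_1$ gives $\dot f_0/f_0<\dot f_1/f_1$. Therefore $\B f_0/f_0>\B f_1/f_1>0$.

For $m\geq2$, take $p=yf_1$. By \eqref{identities}, $\Delta y=1/y-H\cos\psi$. Also $L_0f_1=f_1/y^2$ and $\dot f_1=\kappa\sin\psi$. Hence
\[ L_2p=2(\kappa\sin^2\psi-\kappa_y)-H\cos^2\psi<0 . \]
At the endpoint $y=\sin\theta\sin\psi-\cos\theta\cos\psi$, so
\[ \B p=y\,\B f_1-\sin\theta\sin\psi\cos\psi=-\cos\theta\cos^2\psi-\kappa y^2<0 . \]
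The integrand in \eqref{wronskian} with $f=f_m$ is $Jf_m\big((m^2-4)p/y^2-L_2p\big)$, which is positive while $f_m>0$. So $f_m/p$ is positive and increasing, and $\B f_m/f_m<\B p/p<0$.

Now let $\Sigma$ be a cap, and expand in spherical harmonics on the orbits of the group $O(n)$ fixing $e$. In degree zero the regular solution is $f_0=\ip e\nu=(1+kw)/\ell>0$, and $\B f_0=\ell>0$ by \eqref{B translation}. In degree one the regular solutions are $\ip{e'}X$ with $e'\perp e$. They come from rotations, so they satisfy $\B f=0$, but no nonzero one is $G$-invariant. Their radial part is positive, and the Wronskian comparison with it gives $\B f/f<0$ for the regular radial solution in every higher degree. This proves (1).

For (2), uniqueness shows that $f$ equals its average over $O(n-1)\times O(2)$, respectively $O(n)$. So $f$ is constant on $\partial\Sigma$. Green's formula gives
\[ \int_{\partial\Sigma}f\,\B f_0=c_1\sin\theta\int_\Sigma f_0+c_2\int_{\partial\Sigma}f_0>0 , \]
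and in both cases $\B f_0>0$.
\end{proof}

\begin{remark}
When $n=2$, \eqref{strict} gives $\kappa=\kappa_y$. Then $\B f_1=0$ and Lemma \ref{nondegenerate} fails, in agreement with Nitsche's theorem.
\end{remark}

\section{Properties of the Bonnet Neck}\label{neck}
Fix $\theta\in(0,\pi/2]$ and put $\delta=\cos\theta$, $\sigma=\sin\theta$. On the strip $\R\times[-\frac\pi2,\frac\pi2]$ define
\[ N(s,t)=\big(\delta t+\sin t\cosh s,\ \ s+\delta\cos t\sinh s,\ \ \sigma\cos t\cosh s\big). \]
This map takes values in the half space $\{P\in\R^3:P_3\geq0\}$, and for $\delta=0$ it is half of a catenoid. Its components are harmonic. Direct computation gives the induced metric $\Lambda^2(ds^2+dt^2)$, where $\Lambda=\cosh s+\delta\cos t$, and
\[ \mathbf n=\Lambda^{-1}\big(-\sigma\sin t,\ \sigma\sinh s,\ -\cos t-\delta\cosh s\big),\qquad A=\sigma(dt^2-ds^2). \]
Thus $N$ is minimal, $\mathbf n_3=-\delta$ on its boundary, and $\mathbf n\to(0,\pm\sigma,-\delta)$ as $s\to\pm\infty$.

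Put $\zeta=(P_1,P_3/\sigma)$. For a function of $\zeta$ we write $u=O^*(\omega)$ if $|\zeta|^j|\partial^ju|\le C_j\,\omega$ for all $j\geq0$. On $N$ we have
\[ \zeta=\cosh s\,(\sin t,\cos t)+(\delta t,0),\qquad \cosh s\le|\zeta|\le\cosh s+\pi/2 . \]
If $\zeta_2>0$ then $\zeta_1=\delta t+\zeta_2\tan t$, which determines $t$; if $\zeta_2=0$ then the sign of $\zeta_1$ determines $t$. So $\zeta$ determines $(|s|,t)$. Since $P_2$ has the sign of $s$, the surface $N$ is embedded. The identity $\pm P_2=\delta\zeta_2+|s|-\delta e^{-|s|}\cos t$ shows that its ends $s\to\pm\infty$ are graphs
\begin{equation}\label{ends}
\pm P_2=\delta\zeta_2+\log(2|\zeta|)+O^*(|\zeta|^{-1}).
\end{equation}

The Jacobi operator of $N$ and its linearized contact angle condition are, up to nonvanishing factors,
\[ L_Nf=f_{ss}+f_{tt}+2\sigma^2\Lambda^{-2}f,\qquad \B_Nf=\pm f_t-\delta\Lambda^{-1}f\ \text{ at }t=\pm\tfrac\pi2 . \]

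\begin{lemma}\label{neck kernel}
The bounded solutions of $L_Nf=0$, $\B_Nf=0$ which are even in $t$ are the multiples of $\phi=\Lambda^{-1}\sinh s$.
\end{lemma}
\begin{proof}
In stereographic coordinates the Gauss map is
\[ \frac{\mathbf n_2+i\,\mathbf n_1}{1-\mathbf n_3}=\tan\frac\theta2\,\tanh\frac{s-it}2 . \]
It is a diffeomorphism onto a spherical disk of radius $\theta$ with two boundary points removed, and it pulls back the round metric to $\sigma^2\Lambda^{-2}(ds^2+dt^2)$. On that disk the problem becomes $\Delta f+2f=0$ with $\sigma\,\partial_\beta f=\delta f$ on the boundary, where $\beta$ is the distance from the center. A bounded solution extends across the two points. The regular solution in Fourier mode $m\geq0$ is $(m+\cos\beta)\tan^m(\beta/2)$, and it satisfies
\[ \sigma\,\partial_\beta f-\delta f=(m^2-1)\tan^m(\theta/2)\quad\text{at }\beta=\theta . \]
So the kernel is spanned by $\mathbf n_1$ and $\mathbf n_2=\sigma\phi$, and $\mathbf n_1$ is odd in $t$.
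\end{proof}

\section{Proof of Theorems \ref{thm: ball} and \ref{thm: annulus}}\label{main proof}
Fix $\theta\in[\theta_n,\pi/2]$. Let $\Sigma_+=\C$ and $\Sigma_-=\T$ be given by Lemma \ref{touch}, and let $\delta,\sigma$ be as in Section \ref{neck}. Fix $(c_1,c_2)=(1,0)$ or $(0,1)$. For small $\mu>0$ we will solve
\begin{equation}\label{target}
H=H_*+c_1\mu\ \text{ on }M,\qquad w=\delta+c_2\mu\ \text{ on }\partial M .
\end{equation}
All functions and vector fields below are $G$-invariant. Constants do not depend on the small parameter $\tau$.

Near $K$ we use the coordinates
\[ P=(\chi\sin\varphi_*,\ \varphi-\varphi_*,\ 1-r) \]
on $B/O(n-1)$, and again put $\zeta=(P_1,P_3/\sigma)$. The quotient metric is $|dP|^2+O(|P|)$. The mean curvature of an invariant hypersurface is that of its quotient surface, minus the bounded term $(n-2)\partial_\nu\log x$. The normal of $\Sigma_\pm$ along $K$ is $(0,\pm\sigma,-\delta)$. So near $K$, $\Sigma_\pm$ is a smooth graph
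\[ \pm P_2=F_\pm(\zeta)=\delta\zeta_2+O^*(|\zeta|^2), \]
and $F_\pm\geq0$ by \eqref{cap cone} and \eqref{tube cone}. In the coordinates $\zeta$, the quotient metric of $\Sigma_\pm$ is Euclidean at $\zeta=0$.

Choose smooth vector fields $Z_\pm$ on $B$ which are tangent to $\partial B$, equal $\pm\partial_{P_2}$ near $K$, and satisfy $\lambda=\ip{Z_\pm}\nu>0$ on $\Sigma_\pm$. The \emph{graph} of a small function $v$ on $\Sigma_\pm$ is obtained by flowing each point along $Z_\pm$ for time $v$. Near $K$ it is $\pm P_2=F_\pm+v$. By \eqref{variation}, the linearization of $(H,w|_\partial)$ is
\[ \mathcal Pv=\big(L(\lambda v),\B(\lambda v)\big). \]
By Lemma \ref{nondegenerate} there are smooth $u_\pm$ with $\mathcal Pu_\pm=(c_1,c_2)$, and $u_\pm(0)>0$, where $0$ stands for $\zeta=0$.

\begin{lemma}\label{green}
There are functions $g_\pm$ on $\Sigma_\pm\setminus K$ and constants $d_\pm$ such that $\mathcal Pg_\pm=0$ and $g_\pm=\log|\zeta|+d_\pm+O^*(|\zeta|^{2/3})$ near $K$.
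\end{lemma}
\begin{proof}
Let $g_0$ be smooth off $K$ and equal to $\log|\zeta|$ near $K$. The function $\log|\zeta|$ is harmonic and satisfies the Neumann condition on the flat half plane. Hence the interior component of $\mathcal Pg_0$ is $O^*(|\zeta|^{-1})$, and lies in $L^{3/2}$. The boundary component has the form $a\log|\zeta|+b$ with $a,b$ smooth, so it is the trace of a $W^{1,3/2}$ function. By Lemma \ref{nondegenerate} there is $g_1\in W^{2,3/2}$ with $\mathcal Pg_1=-\mathcal Pg_0$. Near $K$, $g_1$ is a function of the two variables $\zeta$, so it is of class $C^{0,2/3}$. Schauder estimates on dyadic half annuli give $g_1-g_1(0)=O^*(|\zeta|^{2/3})$. Take $g_\pm=g_0+g_1$.
\end{proof}

For small $\tau>0$ define $\mu$ and $p_0$ by the two equations
\begin{equation}\label{matching}
\mu\,u_\pm(0)+\tau d_\pm=\pm p_0+\tau\log(2/\tau).
\end{equation}
Since $u_+(0)+u_-(0)>0$, the number $\mu=\mu(\tau)$ is continuous, positive and comparable to $\tau|\log\tau|$. Also $p_0=O(\tau|\log\tau|)$. Put $v_\pm=\mu u_\pm+\tau g_\pm$. On $\{|\zeta|\le\varrho_0\}$, with $\varrho_0$ small and fixed,
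\begin{equation}\label{outer}
v_\pm=\pm p_0+\tau\log\frac{2|\zeta|}\tau+O^*\big(\mu|\zeta|+\tau|\zeta|^{2/3}\big).
\end{equation}
Let $N_\tau=\tau N+(0,p_0,0)$. By \eqref{ends} and \eqref{outer}, for $\tau^{2/3}\le|\zeta|\le\varrho_0$ the graph functions of the ends of $N_\tau$ differ from $F_\pm+v_\pm$ by
\begin{equation}\label{difference}
O^*\big(|\zeta|^2+\mu|\zeta|+\tau|\zeta|^{2/3}+\tau^2|\zeta|^{-1}\big)=O^*(|\zeta|^2).
\end{equation}

Define the invariant hypersurface $M_\tau$ as follows. Where $|\zeta|\le\tau^{2/3}$ it is given by $N_\tau$. Outside $\{|\zeta|\le2\tau^{2/3}\}$ it is the union of the graphs of $v_+$ and $v_-$. In between, we interpolate the graph functions by a cutoff function of $|\zeta|/\tau^{2/3}$. The normals of the three pieces agree in orientation, and $\partial M_\tau\subset\partial B$.

Let $\varrho$ be a smooth positive function on $M_\tau$ which equals $|\zeta|$ where $|\zeta|\le\varrho_0$ and is comparable to $1$ elsewhere, with bounded derivatives there. Then $\varrho\geq\tau$. If we rescale by $\varrho^{-1}$ about any point, $M_\tau$ has uniformly bounded geometry to all orders. Fix $\alpha\in(0,1)$, and let $\|\cdot\|_{j,\alpha}$ be the H\"older norms of the metric obtained by multiplying the induced metric by $\varrho^{-2}$. For pairs of interior and boundary data put
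\[ \|(e_1,e_2)\|=\|\varrho^2e_1\|_{0,\alpha}+\|\varrho\,e_2\|_{1,\alpha}. \]

We record two consequences of the construction.

First, on $\{|\zeta|\le\varrho_0\}$ we can parametrize the quotient of $M_\tau$ by the coordinates $(s,t)$ of the point of $N_\tau$ on the same sheet with the same $\zeta$. Here $\varrho$ is comparable to $\tau e^{|s|}$, and $|P|\le C\omega$, where
\[ \omega=\varrho+\tau|\log\tau| . \]
By \eqref{difference} and the form of the quotient metric, after rescaling by $\varrho^{-1}$ the geometry of this surface differs from the Euclidean geometry of $N_\tau$ by $O(\omega)$, to all orders. In particular
\begin{equation}\label{operators}
\begin{split}
|(\tau\Lambda)^2Lf-L_Nf|&\le C\omega\,\|f\|_{2,\alpha},\\
|\sigma^{-1}\tau\Lambda\,\B f+\B_Nf|&\le C\omega\,\|f\|_{2,\alpha}.
\end{split}
\end{equation}

Second, for any deformation which is uniformly smooth at scale $\varrho$, the pair $(\varrho H,w)$ depends smoothly on $f/\varrho$ with uniform bounds, where $f$ is the size of the displacement. So, when $f_1/\varrho$ and $f_2/\varrho$ are small, the remainder $Q$ after the linear term of $(H,w|_\partial)$ satisfies
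\begin{equation}\label{quadratic}
\|Q(f_1)-Q(f_2)\|\le\frac C{\min\varrho}\big(\|f_1\|_{2,\alpha}+\|f_2\|_{2,\alpha}\big)\|f_1-f_2\|_{2,\alpha}.
\end{equation}
This estimate is local, and it also holds with more derivatives on both sides.

\begin{lemma}\label{error}
Let $E=(H-H_*-c_1\mu,\ w-\delta-c_2\mu)$ be the error of $M_\tau$ in \eqref{target}. Then $\|E\|\le C\tau^{4/3}|\log\tau|^2$, and the same bound holds with any fixed number of additional derivatives.
\end{lemma}
\begin{proof}
The surface $N_\tau$ is minimal with contact angle $\theta$ in the Euclidean metric. So where $|\zeta|\le2\tau^{2/3}$, the contribution to $\|E\|$ is $O(\varrho\,\omega)=O(\tau^{4/3})$. On the rest, $\mathcal Pv_\pm=\mu(c_1,c_2)$, so $E$ is the quadratic remainder of $v_\pm$ over $\Sigma_\pm$. There $v_\pm$ and its scaled derivatives are $O(\tau|\log\tau|)$, and $\varrho\geq\tau^{2/3}$. Now apply \eqref{quadratic}.
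\end{proof}

\begin{lemma}\label{linear}
For small $\tau$, every invariant $f\in C^{2,\alpha}(M_\tau)$ satisfies
\[ \|f\|_{2,\alpha}\le C|\log\tau|^2\,\|(Lf,\B f)\| . \]
In particular $(L,\B)$ is invertible on invariant functions.
\end{lemma}
\begin{proof}
Define $S$ by $\tau\cosh S=\varrho_0/2$, so that $S=|\log\tau|+O(1)$. If the estimate fails, there are a sequence $\tau\to0$ and functions $f$ with $\|f\|_{2,\alpha}=1$ and $\|(Lf,\B f)\|=o(S^{-2})$. By the Schauder estimates, $\sup|f|$ is bounded away from zero. We pass to subsequences freely.

On compact subsets of $\Sigma_\pm\setminus K$, the functions $f$ converge to a bounded solution of the homogeneous problem. It extends across $K$, so by Lemma \ref{nondegenerate},
\begin{equation}\label{outer zero}
f\to0\quad\text{locally uniformly on }\Sigma_\pm\setminus K .
\end{equation}
On $\{|s|\le S\}$, \eqref{operators} gives
\begin{equation}\label{almost jacobi}
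|L_Nf|+|\B_Nf|\le C\tau e^{|s|}+o(S^{-2}).
\end{equation}
By Lemma \ref{neck kernel}, $f\to a\phi$ on compact subsets of the strip, for some $a\in\R$. Note that $\phi=\pm1+O(e^{-|s|})$ and $\phi_s=O(e^{-|s|})$ as $s\to\pm\infty$.

We claim that $a=0$. Let $m(s)$ be the mean of $f(s,\cdot)$. Integrating \eqref{almost jacobi} in $t$ gives
\[ |m''(s)|\le C\big(e^{-|s|}+\tau e^{|s|}\big)+o(S^{-2}). \]
We apply Taylor's formula at $\pm S/2$. Since $|m|\le1$, the numbers $S\,m'(\pm S/2)$ are bounded, and we may suppose that $\pm S\,m'(\pm S/2)\to b_\pm$. We obtain constants $a_\pm$ such that, uniformly for $0\le s\le S$,
\begin{equation}\label{affine}
m(\pm s)=a_\pm+b_\pm\,\frac sS+O\big(e^{-s}+\tau e^s\big)+o(1).
\end{equation}
Fixing $s$, passing to the limit, and then letting $s\to\infty$ gives $a_\pm=\pm a$. Taking $s=S-R$, passing to the limit with \eqref{outer zero}, and then letting $R\to\infty$ gives $a_\pm+b_\pm=0$. Finally, Green's formula for $f$ and $\phi$ on $\{|s|\le S/2\}$, together with \eqref{almost jacobi}, gives
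\[ m'(S/2)+m'(-S/2)=O\big(e^{-S/2}+\tau e^{S/2}\big)+o(S^{-1})=o(S^{-1}). \]
Thus $b_+=b_-$. Since $b_\pm=\mp a$, we conclude that $a=a_\pm=b_\pm=0$.

Now choose points at which $|f|$ is bounded away from zero. By \eqref{outer zero} and $a=0$, they lie in the strip, with $|s|\to\infty$ and $S-|s|\to\infty$. After translating in $s$, the functions $f$ converge to a nonzero bounded harmonic function on the strip with Neumann boundary condition. Such a function is constant, but its mean is zero by \eqref{affine}. This contradiction proves the estimate. Invertibility follows because the index is zero.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm: ball}}]
Let $q$ be a smooth function on $\R$ with $q(w)=w/(1-w^2)$ for $w$ near $\delta$, and put $Z=\nu-q(w)X^\top$ along $M_\tau$. By Lemma \ref{error}, $w$ is close to $\delta$ on $\partial M_\tau$. So $Z$ is tangent to $\partial B$ there, with $Z^\partial=0$, and $\ip Z\nu=1$ everywhere. Let $\exp$ be the exponential map of the round metric $4(1+|X|^2)^{-2}|dX|^2$, in which $\partial B$ is totally geodesic. For a small function $f$, let $M_{\tau,f}$ be the image of $M_\tau$ under $\exp(fZ)$. Its boundary lies in $\partial B$.

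By \eqref{variation}, $M_{\tau,f}$ solves \eqref{target} if and only if
\begin{equation}\label{fixed point}
(Lf,\B f)=-E-\big(f\ip Z{\nabla H},\,0\big)-Q(f),
\end{equation}
where $H$ is the mean curvature of $M_\tau$. By Lemma \ref{error} and $\varrho\geq\tau$, the middle term on the right has norm at most $C\tau^{1/3}|\log\tau|^2\|f\|_{2,\alpha}$. Apply $(L,\B)^{-1}$ to the right side of \eqref{fixed point}, and restrict to $\|f\|_{2,\alpha}\le\tau^{5/4}$. By \eqref{quadratic} and Lemmas \ref{error} and \ref{linear}, the resulting map has Lipschitz constant at most $C\tau^{1/4}|\log\tau|^2$, and its value at $f=0$ has norm at most $C\tau^{4/3}|\log\tau|^4$. For small $\tau$ it is therefore a contraction of this ball. Its fixed point gives a solution $M=M_{\tau,f}$ of \eqref{target}, which is smooth by elliptic regularity.

We next show that $M$ is embedded. On bounded subsets of the strip, $\tau^{-1}M_\tau$ converges in the quotient to the embedded surface $N$. On the rest of $\{|\zeta|\le\varrho_0\}$ the quotient consists of two graphs of bounded slope. For $|\zeta|\le\tau^{2/3}$ their separation in $P_2$ is at least $2\tau|s|$. For $|\zeta|\geq\tau^{2/3}$, by \eqref{outer} and $F_\pm\geq0$, it is at least
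\[ \tfrac23\,\tau|\log\tau|-C\varrho_0\,\tau|\log\tau|-C\tau , \]
which exceeds $\tau$ if $\varrho_0$ was chosen small. Elsewhere $M_\tau$ is close to two disjoint embedded pieces, by \eqref{K}. Hence there is $c>0$ such that, for points of $M_\tau$ at distance less than $c\tau$, the intrinsic and extrinsic distances are uniformly comparable. The map $\exp(fZ)$ moves points by $O(\tau^{5/4})$, and its differential differs from the inclusion by $O(\tau^{1/4})$. It is therefore injective. Since $M_\tau$ meets $\partial B$ only along its boundary and uniformly transversally, the same bounds show that interior points remain in the open ball.

The quotient of $\C$ by $O(n-1)$ is a half disk with its diameter in $\{x=0\}$. The quotient of $\T$ is a disk disjoint from $\{x=0\}$. The quotient of $M_\tau$ is their boundary connected sum, formed at a point of the curved side of the half disk. It is thus diffeomorphic to the half disk by a map which is the natural identification near $\{x=0\}$. This map lifts to a diffeomorphism of $M_\tau$, and hence of $M$, with $\C\cong B^n$.

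As $\tau\to0$, $M$ converges to $\C\cup\T$ in $C^2$ away from $K$. By \eqref{curvatures}, $M$ therefore has points at which no principal curvature has multiplicity $n-1$ or more. So it is neither umbilical nor a hypersurface of revolution.

Finally, $\mu(\tau)$ takes every sufficiently small positive value. The choice $(c_1,c_2)=(1,0)$ proves part (1). The choice $\theta=\theta_n$, $H_*=0$, $(c_1,c_2)=(0,1)$ proves part (2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm: annulus}}]
Let $R$ be the reflection in $e^\perp$, and enlarge $G$ by $R$. The caps $\C$ and $R\C$ are disjoint, because $\ip Xe>0$ on $\C$. They meet $\T$ along $K$ and $RK$, respectively. Take $\Sigma_+=\C\cup R\C$, and carry out the construction equivariantly at both orbits, so that $g_-$ is singular along $K\cup RK$. Lemma \ref{nondegenerate} applies to each piece, and every estimate near $RK$ is the mirror image of the one near $K$. The proof of Theorem \ref{thm: ball} thus gives an embedded, non-rotational solution of \eqref{target}.

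Its quotient by $O(n-1)$ is a boundary connected sum of a disk and two half disks, that is, a rectangle with two opposite sides in $\{x=0\}$. This is also the quotient of $S^{n-1}\times[0,1]$. A diffeomorphism of the rectangles which respects equivariant tubular neighborhoods of those two sides lifts to the hypersurfaces.
\end{proof}

\begin{remark}
In the free boundary case the mean curvature can be estimated. With $T=\tan\varphi_*$, we have $H_*=nT$ by \eqref{cap cone}. On $\partial\T$ we have $\kappa_y=1/T$ and $\kappa=(2n-2)T-1/T$. So \eqref{curvatures} gives
\[ \frac n{\sqrt{2n-3}}<H_*<\frac n{\sqrt{n-1}} . \]
In particular, the free boundary examples constructed here stay away from $H=0$.
\end{remark}

\end{document}
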